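\documentclass{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\title{Spectral genus and the mixing time of periodic hexagon tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
We consider random lozenge tilings of a hexagon of size $n$ with arbitrary positive doubly periodic weights, and the Glauber dynamics that samples them by local flips. We prove that the mixing time is governed by the genus of the spectral curve. It is polynomial in $n$ if the genus is zero, and it is $e^{\Theta(n)}$ if the genus is positive. For the weights whose matrix-valued orthogonal polynomials were studied by Groot and Kuijlaars, mixing is fast precisely when the parameters have period one or two.

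The lower bound is a case of a general theorem. For periodic dimer models on the hexagonal, square and many other lattices, in any simply connected domain whose limit shape contains a gas bubble, every local reversible dynamics is exponentially slow. The proof uses no formula for the correlation kernel. The polynomial bound comes from a conservation law that holds in genus zero.
\end{abstract}

\section{Introduction and a dichotomy for the hexagon} \label{sec:intro}

The purpose of this paper is to determine, for every doubly periodic weighting of the lozenge tilings of a hexagon, whether local moves produce a random tiling in polynomial time. This section contains the results for the hexagon. The theorem on general domains and graphs that lies behind the lower bound is stated in Section~\ref{sec:general}. Throughout, $c$ and $K$ denote small and large positive constants that do not depend on $n$ and may change from line to line.

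\subsection{The model} \label{subsec:model}

We use the coordinates of \cite{GK}. A tiling of the $ABC$-hexagon is a system of $A$ non-intersecting paths with steps $(1,0)$ and $(1,1)$, going from $(0,0),\ldots,(0,A-1)$ to $(L,C),\ldots,(L,A+C-1)$, where $L=B+C$. The three types of lozenges are the horizontal steps, the diagonal steps, and the \emph{holes}, that is, the lattice points that no path visits. \emph{Column} $m$ consists of the points with first coordinate $m$. Each lozenge gets a positive weight that depends on its type and on its position modulo $p$ in both coordinates. The probability $\pi$ of a tiling is proportional to the product of the weights of its lozenges.

A tiling is also a pile of cubes, that is, an order ideal $I$ in the box $\{1,\ldots,B\}\times\{1,\ldots,C\}\times\{1,\ldots,A\}$. We orient the picture so that adding a cube moves one path up by one unit in one column. The column of the cube $(X,Y,Z)$ is determined by $X-Y$. Adding or removing one cube is a \emph{flip}. A step of the \emph{Glauber dynamics} picks a uniformly random place in the hexagon and resamples, according to $\pi$, among the at most two tilings related by a flip at that place. Its relaxation time $\Trel$ is the inverse of the spectral gap, and $\Tmix$ is its total variation mixing time. Since $\min\pi\geq e^{-Kn^2}$ when $A,B,C\leq n$, we have \cite[Chapter 12]{LPW}
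\begin{equation} \label{eq:relmix}
(\Trel-1)\log 2\leq \Tmix\leq Kn^2\,\Trel .
\end{equation}

\subsection{Mixing time and genus}

After a gauge transformation the holes have weight one. The \emph{spectral curve} is then $\det(\lambda I_p-W(z))=0$, where $W$ is the product of the symbols of $p$ consecutive transition matrices. The powers of $W$ give the weight of the matrix-valued orthogonal polynomials (MVOPs) of the model \cite{DK,GK}. The spectral curve is a Harnack curve, and its geometric genus $g$ is the number of gaseous phases \cite{KO,KOS}. In particular, whether $g=0$ does not depend on the choice of fundamental domain.

\begin{theorem} \label{thm:hexagon}
Fix positive doubly periodic weights. Let $A,B,C\leq n$ be such that $A/n$, $B/n$, $C/n$ have positive limits as $n\to\infty$. Then the following hold for large $n$.
\begin{enumerate}
\item[\rm (a)] If $g=0$, then $\Tmix\leq n^K$.
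\item[\rm (b)] If $g\geq1$, then both $\Trel$ and $\Tmix$ lie between $e^{cn}$ and $e^{Kn}$.
\end{enumerate}
\end{theorem}

Part (a) covers all $2\times2$-periodic weights, among them those of \cite{Ch,CDKL}. Part (b) covers generic weights of any period $p\geq3$, and also the genus one family of \cite{Kui,vHK}. We do not optimize the exponent in (a), and we do not identify the limit of $n^{-1}\log\Tmix$ in (b).

For uniform weights, polynomial mixing is due to Luby, Randall and Sinclair \cite{LRS} and Randall and Tetali \cite{RT}. The bound was improved by Wilson \cite{Wi}, and Aggarwal and Toninelli \cite{AT} recently found the exponent for the regular hexagon. The arguments of \cite{LRS,Wi} rest on the fact that the volume between two coupled tilings does not grow on average. Laslier and Toninelli \cite{LT} extended this to some other lattices without gaseous phases, and explained heuristically why it should fail when there is one. Bhakta and Randall \cite{BR} proved exponential lower bounds on the square-octagon lattice for sufficiently extreme weights. In Theorem~\ref{thm:hexagon} there is no such condition: opening an arbitrarily small oval of the spectral curve changes the mixing time from polynomial to exponential.

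\subsection{Periodic parameters $\alpha_j$}

In the model of Groot and Kuijlaars \cite{GK}, the horizontal step from $(j-1,y)$ has weight $\alpha_j>0$ if $y$ is even, and all other lozenges have weight one. They reduce the MVOPs to scalar orthogonal polynomials when $(\alpha_j)$ has period one or two, and they point out that higher genus prevents this for longer periods. The same threshold appears in the dynamics.

\begin{corollary} \label{cor:alpha}
Let $(\alpha_j)$ be periodic. For hexagons as in Theorem~\ref{thm:hexagon}, the mixing time is polynomial in $n$ if $\alpha_{j+2}=\alpha_j$ for all $j$, and it is $e^{\Theta(n)}$ otherwise.
\end{corollary}

\section{Results for general domains} \label{sec:general}

\subsection{Discussion} \label{subsec:setting}

Let $G$ be a connected bipartite graph, embedded in the plane with bounded faces and carrying positive edge weights $\nu$. We assume that the graph, its colouring and its weights are $\Z^2$-periodic with finite quotient. Fix a periodic perfect matching $M_0$. A \emph{height function} is an integer function $h$ on the faces such that, for each edge $e$ directed from black to white,
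\begin{equation} \label{eq:height}
h(\text{left of }e)-h(\text{right of }e)+1_{M_0}(e)\in\{0,1\}.
\end{equation}
The edges for which this equals $1$ form a perfect matching $M$, and $M$ determines $h=h_M$ up to a constant. The Newton polygon $N$ is the convex hull of the slopes of the $\Z^2$-periodic matchings. We assume that it has non-empty interior, and that
\begin{enumerate}
\item[(H)] each vertex of $N$ is the slope of exactly one $\Z^2$-periodic perfect matching, and no edge belongs to all of these matchings.
\end{enumerate}
This holds for the hexagonal and square lattices with any periodic weights. There each of these matchings consists of all edges that point in one direction from black to white.

Let $\Omega$ be a bounded simply connected domain with piecewise smooth boundary. Let $\Lambda_n$ be finite sets of faces, with connected complements, such that $n^{-1}\Lambda_n$ approximates $\Omega$. We consider height functions that agree outside $\Lambda_n$ with a given height function $h_n^0$, whose rescaled boundary values converge. They correspond to the perfect matchings of a finite subgraph $G_n$ of $G$, and $\pi_n$ denotes the dimer measure on $G_n$ with weights $\nu$.

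Let $\sigma:N\to\R$ be the surface tension and put $\mathcal F(u)=\int_\Omega\sigma(\nabla u)$. A Lipschitz function $u$ is \emph{admissible} if it has the limiting boundary values and $\nabla u\in N$ a.e. The \emph{limit shape} $h_*$ is the admissible minimizer of $\mathcal F$. The variational principle \cite{CKP,KOS,Kuc,Sh} says that for every $\varepsilon>0$ and every admissible $u$,
\begin{gather}
\pi_n\bigl(\|n^{-1}h(n\,\cdot)-h_*\|_\infty<\varepsilon\bigr)\to1, \label{eq:LLN}\\
\liminf_{n\to\infty}n^{-2}\log\pi_n\bigl(\|n^{-1}h(n\,\cdot)-u\|_\infty<\varepsilon\bigr)\geq \mathcal F(h_*)-\mathcal F(u). \label{eq:LDP}
\end{gather}
A slope in $\inter N$ is \emph{gaseous} if $\sigma$ is not differentiable there.

\subsection{Gas bubbles and slow mixing}

\begin{definition} \label{def:bubble}
The limit shape has a \emph{gas bubble} if there are a gaseous slope $s_0$ and a connected open set $U$ with $\overline U\subset\Omega$, such that $h_*$ is $C^1$ near $\overline U$, and $\nabla h_*$ takes the value $s_0$ in $U$ but not on $\partial U$.
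\end{definition}

\begin{theorem} \label{thm:slow}
Suppose that the limit shape has a gas bubble. Then there are $\varepsilon,c>0$ such that the following holds for large $n$. If a Markov chain is reversible with respect to $\pi_n$, and each of its transitions changes the matching only inside some strip of width $\varepsilon n$, then its spectral gap is at most $e^{-cn}$.
\end{theorem}

Besides single flips, this includes tower moves as in \cite{LRS} and updates of blocks of small macroscopic size. Outside the hexagon it applies, for example, to the doubly periodic Aztec diamonds whose gas bubbles are described in \cite{BB,DK}.

The slow variable is the height of the bubble. It is not fixed by the boundary values; for the Aztec diamond its fluctuations were found by Berggren and Nicoletti \cite{BN}. To change it, a level line has to sweep across the bubble. The following proposition shows that this is exponentially unlikely.

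\begin{proposition} \label{prop:flat}
Suppose that the limit shape has a gas bubble, and let $\mu$ be the gaseous Gibbs measure with slope $s_0$. Then there are $c>0$ and discs $D_n\subset nU$ of radius $cn$ such that, for large $n$, the restrictions of $\pi_n$ and $\mu$ to the edges in $D_n$ are at total variation distance at most $e^{-cn}$.
\end{proposition}

For the two-periodic Aztec diamond, couplings with the gas have been derived from the explicit correlation kernel \cite{BCJ}. Here the only input about the domain is the limit shape. The difficulty is that \eqref{eq:LLN} and \eqref{eq:LDP} concern probabilities on the scale $e^{-n^2}$, whereas one level line only costs $e^{-cn}$.

\subsection{Overview of the rest of the paper}

Section~\ref{sec:dimers} collects facts on periodic dimer models and proves inequalities for matchings with defects. In Section~\ref{sec:flat} we use them to build a potential that plays the role of a $g$-function, and we prove Proposition~\ref{prop:flat}. Theorem~\ref{thm:slow} is proved in Section~\ref{sec:slow}, and Theorem~\ref{thm:hexagon}(b) in Section~\ref{sec:hexb}. Section~\ref{sec:hexa} can be read independently of these and treats genus zero.

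\section{Periodic dimer models} \label{sec:dimers}

\subsection{Gibbs measures}

For $s=(s_1,s_2)$ we write $s^\perp=(s_2,-s_1)$. By \eqref{eq:height}, for a periodic matching with slope $s$, the sum of the vectors $w-b$ over its edges $bw$ in a fundamental domain is $s^\perp$ plus a constant. Here $b$ is black and $w$ is white. For $\beta\in\R^2$ let $\nu_\beta(bw)=\nu(bw)e^{\beta\cdot(w-b)}$. We use the following results of Kenyon, Okounkov and Sheffield \cite{KOS}.
\begin{enumerate}
\item[(K1)] The function $\sigma$ is continuous on $N$ and strictly convex in $\inter N$. At the non-integer points of $\inter N$ it is smooth with positive definite Hessian. For $s\in\inter N$ we put $\mathcal B(s)=(\partial\sigma(s))^\perp$, where $\partial\sigma$ is the subdifferential.
\item[(K2)] If $\beta\in\mathcal B(s)$, then the dimer measures with weights $\nu_\beta$ on the tori $G/T\Z^2$ converge, along a sequence $T\to\infty$, to an ergodic Gibbs measure $\mu_\beta$ with slope $s$.
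\item[(K3)] If $s_0$ is gaseous, then $\mu_\beta=\mu$ is the same for all $\beta$ in the interior of $\mathcal A=\mathcal B(s_0)$. The compact convex set $\mathcal A$ is a hole of the amoeba of the spectral curve. It has non-empty interior and is bounded by an analytic oval, so it is strictly convex.
\end{enumerate}
It follows that the line tension
\[ \tau(v)=\max_{\beta\in\mathcal A}\beta\cdot v \]
is $C^1$ away from the origin, with $\nabla\tau\in\partial\mathcal A$, and that $\tau(v)+\tau(-v)\geq c|v|$.

\subsection{The degree of the gradient}

\begin{lemma} \label{lem:degree}
Let $U\subset\Omega$ and $\Delta\subset\inter N$ be non-empty, open and connected. If $h_*$ is $C^1$ in $U$ and $\nabla h_*:U\to\Delta$ is proper, then this map has negative degree. In particular it is onto.
\end{lemma}

\begin{proof}
Let $U'\subset U$ be the open set where $\nabla h_*\notin\Z^2$. By (K1) and elliptic regularity, $h_*$ is smooth in $U'$ and satisfies $\operatorname{tr}(D^2\sigma(\nabla h_*)D^2h_*)=0$. Thus at each point of $U'$, either $D^2h_*=0$ or $\det D^2h_*<0$. If the first alternative held throughout $U'$, then $\nabla h_*$ would take countably many values on $U$. It would then be constant, hence not proper. So the image has an interior point, and by Sard's theorem it contains a regular value outside $\Z^2$. All preimages of this value have negative Jacobian.
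\end{proof}

\subsection{Lines and defects}

Given perfect matchings $M$ and $M'$, direct the edges of $M\setminus M'$ from black to white and those of $M'\setminus M$ from white to black. They form disjoint directed loops and infinite paths, which we call the \emph{lines} of $(M,M')$. They are the level lines of $h_M-h_{M'}$, with the larger value on the left. For distinct black vertices $x,y$, we write $x\to y$ for the event that a line runs from $x$ to $y$. An \emph{alternating path} for $M$ is a simple path that uses edges of $M$ from black to white and other edges from white to black.

Let $\Gamma$ be a finite weighted bipartite graph with dimer partition function $Z(\Gamma)>0$. For black vertices $x,y$, let $\Gamma_{x,y}$ be obtained by adding a second copy of $y$ and deleting $x$, and put
\[ \rho(x,y)=Z(\Gamma_{x,y})/Z(\Gamma). \]
Note that $\rho(x,x)=1$. The switching arguments in the next lemma go back to Jerrum and Sinclair \cite{JS}. Part (a) is a form of an inequality used in \cite{JSV}.

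\begin{lemma} \label{lem:defects}
\begin{enumerate}
\item[\rm (a)] We have $\rho(x,y)\rho(y,z)\leq2\rho(x,z)$.
\item[\rm (b)] If with probability at least $q$ the random matching of $\Gamma$ has an alternating path from $x$ to $y$ with at most $\ell$ edges, then $\rho(x,y)\geq qe^{-K\ell}$. Here $K$ depends only on the maximal degree and on bounds for the weights.
\item[\rm (c)] Suppose that $\Gamma$ and $\Gamma'$ both contain a finite piece $G'$ of $G$, on which their weights are $\nu_\beta$ and $\nu_{\beta'}$ respectively. Then for independent random matchings $M$ of $\Gamma$ and $M'$ of $\Gamma'$,
\[ \prob(x\to y\text{ inside }G')\leq\rho(x,y)\rho'(y,x)e^{(\beta-\beta')\cdot(y-x)}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $x\neq y\neq z$. Take matchings $M$ of $\Gamma_{x,y}$ and $M'$ of $\Gamma_{y,z}$, and regard the added copies $y'$ and $z'$ as separate vertices. The path in $M\cup M'$ that starts at $x$ enters black vertices by edges of $M$, so it ends at $y$ or at $y'$. Exchange $M$ and $M'$ along this path. Each of the new matchings covers exactly one of $y,y'$, which we call $y$. We obtain a matching of $\Gamma$ and one of $\Gamma_{x,z}$, with the same product of weights. The map is at most two-to-one.

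(b) There are at most $e^{K\ell}$ candidate paths, so one of them is alternating with probability at least $qe^{-K\ell}$. Switching along it, with the last edge attached to the added copy of $y$, is an injection into the matchings of $\Gamma_{x,y}$. It changes the weight by a factor of at least $e^{-K\ell}$.

(c) Exchange $M$ and $M'$ along the line from $x$ to $y$, attaching its first and last edges to the added copies of $x$ and $y$. This gives matchings of $\Gamma_{x,y}$ and $\Gamma'_{y,x}$. The map is injective, because the line is recovered by following the new matchings from the added copy of $x$. The product of the weights is multiplied by $e^{(\beta'-\beta)\cdot(y-x)}$.
\end{proof}

\subsection{Short alternating paths}

\begin{lemma} \label{lem:routing}
For each compact $N_0\subset\inter N$ there are $K,\delta_0,r_0>0$ with the following property. Let $r\geq r_0$, and let $x,y$ be black vertices with $|x-y|\leq r$. Suppose that on the disc of radius $Kr$ around $x$, the function $h_M$ is within $\delta_0r$ of an affine function with slope $s\in N_0$. Then this disc contains an alternating path for $M$ from $x$ to $y$ with at most $Kr$ edges.
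\end{lemma}

\begin{proof}
Let $s_1,\ldots,s_d$ be the vertices of $N$ in cyclic order, let $M_i$ be the matchings from (H), and put $v_i=(s-s_i)^\perp$. Choose $\beta_i$ so that $s_i$ is the only maximizer of $t\mapsto\beta_i\cdot t^\perp$ on $N$. Then $M_i$ is the unique solution of an assignment problem on $G/\Z^2$. Strict complementary slackness gives a function $g_i$ on the vertices, with $g_i(v)+\beta_i\cdot v$ periodic, such that $g_i(w)-g_i(b)$ is zero for $bw\in M_i$ and positive for all other edges. So along a line of $(M,M_i)$, the function $g_i$ increases by at least $c$ every two steps.

Such a line is a level line of $h_M-h_{M_i}$. Inside the disc it therefore stays within $O(\delta_0r)$ of a straight line parallel to $v_i$. Since $-\beta_i\cdot v_i\geq c$, it crosses the disc in the direction $+v_i$, and it needs $O(R+1)$ edges to advance a distance $R$. Moreover, every point of the disc is within $O(\delta_0r)$ of such a line.

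By (H), the edge of $M$ at $x$ is missing from some $M_i$, so $x$ lies on a line of $(M,M_i)$. Likewise $y$ lies on a line of some $(M,M_j)$. The vectors $v_1,\ldots,v_d$ positively span the plane, and cyclically consecutive ones are non-parallel, both uniformly for $s\in N_0$. Hence $x$ can be joined to $y$ by a polygon with between $d$ and $2d$ sides, of lengths between $r$ and $O(r)$, whose successive directions are $v_i,v_{i+1},\ldots,v_j$, with indices modulo $d$. We choose $K$ large in terms of this bound, and then $\delta_0$ small and $r_0$ large.

Replace each side of the polygon by a nearby line of the corresponding pair, using the lines through $x$ and $y$ for the first and last sides. Consecutive lines cross near the corners of the polygon, and so by planarity they share a vertex there. Following them in turn and erasing loops gives the required path.
\end{proof}

We write $\rho_n$ for the function $\rho$ of the graph $G_n$. Let $V$ be an open set with $\overline V\subset\Omega$. When $\pi_n$ is involved, $x\to y$ will mean that the line stays in $nV$ between $x$ and $y$.

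\begin{lemma} \label{lem:swap}
Let $M$ and $M'$ be independent.
\begin{enumerate}
\item[\rm (a)] If $M\sim\pi_n$ and $M'\sim\mu_\beta$, with slope in $\inter N$, then $\prob(x\to y)\leq K_\beta\,\rho_n(x,y)e^{-\beta\cdot(y-x)}$.
\item[\rm (b)] If $M\sim\pi_n$ and $M'\sim\mu$, then $\prob(x\to y)\leq K\rho_n(x,y)e^{-\tau(y-x)}$.
\item[\rm (c)] If $M\sim\mu$ and $M'\sim\mu$, then $\prob(x\to y)\leq Ke^{-c|y-x|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the function $\rho'$ of the torus $G/T\Z^2$ with weights $\nu_\beta$ is bounded, for large $T$ in the sequence of (K2). A related use of translation invariance appears in \cite{KRS}. For $v\in\Z^2$, Lemma~\ref{lem:defects}(a) gives
\[ \rho'(y,y+v)^T\leq2^{T-1}\rho'(y,y+Tv)=2^{T-1}, \]
so $\rho'(y,y+v)\leq2$. Given $x$ and $y$, choose $v$ so that $y+v$ is at bounded distance from $x$. By the ergodic theorem, the hypothesis of Lemma~\ref{lem:routing} holds with $\mu_\beta$-probability at least $1/2$ for some fixed large $r$. By (K2) and Lemma~\ref{lem:defects}(b) we get $\rho'(x,y+v)\geq c$. Hence $\rho'(y,x)\leq2\rho'(y,y+v)/\rho'(x,y+v)\leq K_\beta$.

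Part (a) now follows from Lemma~\ref{lem:defects}(c) by letting $T\to\infty$. By (K3), the constant $K_\beta$ is uniform for $\beta\in\inter\mathcal A$, and optimizing over $\beta$ gives (b). For (c) we apply Lemma~\ref{lem:defects}(c) to two tori with $\beta,\beta'\in\inter\mathcal A$, and obtain the bound $Ke^{-\tau(y-x)-\tau(x-y)}$.
\end{proof}

\section{Proof of Proposition \ref{prop:flat}} \label{sec:flat}

Choose $0<\theta<1$ smaller than $\operatorname{dist}(s_0,\partial N)$ and than $\min_{\partial U}|\nabla h_*-s_0|$. We replace $U$ by a component of $\{x\in U:|\nabla h_*(x)-s_0|<\theta\}$ on which $s_0$ is attained. Then $|\nabla h_*-s_0|=\theta$ on $\partial U$, and Lemma~\ref{lem:degree} gives
\begin{equation} \label{eq:degree}
\deg(\nabla h_*,U,s_0)\neq0.
\end{equation}
Let $V$ be a connected neighbourhood of $\overline U$, so small that $\overline V\subset\Omega$, that $h_*$ is $C^1$ near $\overline V$, and that $\nabla h_*\in\inter N\setminus\Z^2$ on $\overline V\setminus U$.

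The assertion of the proposition becomes weaker when $c$ decreases. So it suffices to show that every sequence of values of $n$ has a subsequence along which it holds for some $c>0$.

\subsection{The potential $\psi$}

Fix a point of $U$, let $x_n$ be a black vertex closest to its dilation by $n$, and put $\psi_n(x)=\log\rho_n(x_n,x)$. Fix a small $r>0$. By \eqref{eq:LLN} and the uniform continuity of $\nabla h_*$, Lemma~\ref{lem:routing} applies at scale $rn$ throughout $nV$ with probability tending to one. By Lemma~\ref{lem:defects}(b), for large $n$,
\[ \rho_n(x,y)\geq e^{-Krn}\qquad\text{for }x,y\in nV,\ |x-y|\leq rn, \]
with $K$ independent of $r$. As $V$ is connected, Lemma~\ref{lem:defects}(a) shows that $\psi_n$ is finite at the vertices under consideration, and that $|\psi_n(x)-\psi_n(y)|\leq Krn+\log2$ for such $x,y$. By the Arzel\`a--Ascoli argument we may pass to a subsequence along which $n^{-1}\psi_n(n\,\cdot)$ converges locally uniformly in $V$ to a locally Lipschitz function $\psi$.

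Lemma~\ref{lem:defects}(a) also gives $\rho_n(x,y)\leq2e^{\psi_n(y)-\psi_n(x)}$. Thus Lemma~\ref{lem:swap} implies
\begin{align}
\prob(x\to y)&\leq K_\beta\,e^{\psi_n(y)-\psi_n(x)-\beta\cdot(y-x)} &&\text{under }\pi_n\otimes\mu_\beta, \label{eq:liquidbound}\\
\prob(x\to y)&\leq K\,e^{\psi_n(y)-\psi_n(x)-\tau(y-x)} &&\text{under }\pi_n\otimes\mu. \label{eq:gasbound}
\end{align}

\subsection{The gradient of $\psi$}

\begin{lemma} \label{lem:gradient}
At every point $x\in V$ where $\psi$ is differentiable, $\nabla\psi(x)\in\mathcal B(\nabla h_*(x))$.
\end{lemma}

\begin{proof}
Put $s=\nabla h_*(x)$. Take $s'\neq s$ in $\inter N\setminus\Z^2$, write $\mathcal B(s')=\{\beta'\}$, and let $v=(s-s')^\perp$. Fix $\delta>0$. For small $r$, consider the rectangle of width $2\delta r$ whose axis goes from $x-rv$ to $x+rv$, and dilate it by $n$.

Let $(M,M')\sim\pi_n\otimes\mu_{\beta'}$. By \eqref{eq:LLN} and the ergodic theorem, with probability tending to one, $h_M-h_{M'}$ is within $\frac12\delta rn|s-s'|$ of an affine function with slope $s-s'$ on this rectangle. Then all its values on the left side exceed all its values on the right side. So some line runs through the rectangle from the rear side to the front side. Hence there are black vertices $x',y'$, at bounded distance from these two sides, with $\prob(x'\to y')\geq cn^{-4}$. By \eqref{eq:liquidbound},
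\[ \psi_n(y')-\psi_n(x')\geq\beta'\cdot(y'-x')-O(\log n). \]
Letting $n\to\infty$, then $r\to0$, and then $\delta\to0$, we obtain $(\nabla\psi(x)-\beta')\cdot(s-s')^\perp\geq0$.

Now take $s'=s-te$ for a unit vector $e$, and let $t\downarrow0$. The limit points of $\beta'$ lie in $\mathcal B(s)$, so
\[ \nabla\psi(x)\cdot e^\perp\geq\min_{\beta\in\mathcal B(s)}\beta\cdot e^\perp. \]
This holds for all $e$, and $\mathcal B(s)$ is compact and convex. The lemma follows.
\end{proof}

\subsection{A point that lines cannot pass}

\begin{lemma} \label{lem:point}
There is a closed disc in $U$, with centre $z$ and radius $t$, such that at least one of the numbers
\begin{equation} \label{eq:twomax}
\max_{|y-z|=t}\bigl[\psi(y)-\psi(z)-\tau(y-z)\bigr],\qquad
\max_{|x-z|=t}\bigl[\psi(z)-\psi(x)-\tau(z-x)\bigr]
\end{equation}
is negative.
\end{lemma}

\begin{proof}
Fix $\beta_0\in\inter\mathcal A$. At points of $V$ where $\nabla h_*\neq s_0$, the set $\mathcal B(\nabla h_*(x))$ is a single point $\beta(x)$, which depends continuously on $x$. Put $v(x)=(\nabla h_*(x)-s_0)^\perp$. Monotonicity of $\partial\sigma$ gives $\beta(x)\cdot v(x)\geq\tau(v(x))$, and therefore
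\begin{equation} \label{eq:monotone}
(\beta(x)-\beta_0)\cdot v(x)>0.
\end{equation}

Let $\omega$ be a smooth compactly supported probability density, and define
\[ \beta_r(z)=\int\nabla\psi(z+ru)\,\omega(u)\,du. \]
By Lemma~\ref{lem:gradient}, $\beta_r\to\beta$ as $r\to0$, locally uniformly where $\nabla h_*\neq s_0$. For small $r$, the field $\beta_r-\beta_0$ is therefore homotopic to $v$ on $\partial U$ through non-vanishing fields. By \eqref{eq:degree} there is $z_r\in U$ with $\beta_r(z_r)=\beta_0$. Along a sequence $r\to0$ the points $z_r$ converge, and by \eqref{eq:monotone} their limit $z_0$ satisfies $\nabla h_*(z_0)=s_0$. In particular $z_0\in U$.

Along a further subsequence, the functions $u\mapsto r^{-1}(\psi(z_r+ru)-\psi(z_r))$ converge locally uniformly on $\R^2$ to a function $\Psi$ with $\Psi(0)=0$ and
\begin{equation} \label{eq:mean}
\int\nabla\Psi(u)\,\omega(u)\,du=\beta_0.
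\end{equation}
By Lemma~\ref{lem:gradient} and the upper semicontinuity of $\partial\sigma$, we have $\nabla\Psi\in\mathcal A$ a.e. Thus $\Psi(u')-\Psi(u)\leq\tau(u'-u)$ for all $u,u'$.

Suppose that the lemma is false. We apply this to the discs with centre $z_r$ and radius $Rr$, and let $r\to0$. For every $R>0$ we find points $x_R,y_R$ of norm $R$ with $\Psi(y_R)\geq\tau(y_R)$ and $-\Psi(x_R)\geq\tau(-x_R)$. Consequently, for all $u$,
\[ \tau(y_R)-\tau(y_R-u)\leq\Psi(u)\leq\tau(u-x_R)-\tau(-x_R). \]
Let $R\to\infty$ along a sequence for which $y_R/R$ and $x_R/R$ converge. Since $\tau$ is homogeneous and $C^1$, we get $\beta_+\cdot u\leq\Psi(u)\leq\beta_-\cdot u$ for all $u$, with $\beta_\pm\in\partial\mathcal A$. This forces $\Psi(u)=\beta_+\cdot u$, which contradicts \eqref{eq:mean} because $\beta_0\notin\partial\mathcal A$.
\end{proof}

\subsection{Conclusion of the proof}

Suppose that the first number in \eqref{eq:twomax} is negative. The other case is the same with the lines followed backwards. By continuity there is a small disc $D$ around $z$ such that
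\[ \psi_n(y)-\psi_n(x)-\tau(y-x)\leq-cn \]
for large $n$, whenever $x$ is at bounded distance from $nD$ and $y$ is at bounded distance from the circle with centre $nz$ and radius $nt$. Let $(M,M')\sim\pi_n\otimes\mu$. By \eqref{eq:gasbound} and a union bound, with probability at least $1-e^{-cn}$, no line that meets $nD$ goes on to reach this circle. Then every line that meets $nD$ is a loop inside the circle.

On this event, exchange $M$ and $M'$ along all these loops. This is an involution of the event. It preserves the measure, because both measures are Gibbs for the weights $\nu$. It interchanges the restrictions of $M$ and $M'$ to $nD$. So the laws of these restrictions are at total variation distance at most $e^{-cn}$, which proves Proposition~\ref{prop:flat}. \qed

\section{Proof of Theorem \ref{thm:slow}} \label{sec:slow}

We keep the sets $U$ and $V$ of Section~\ref{sec:flat}. Write the radius of $D_n$ as $100\ell$, with $\ell=\varepsilon n$, and let $D_n'$ be the concentric disc of radius $50\ell$.

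\subsection{The height of the bubble}

Let $M_1,M_2$ be independent samples from $\pi_n$, with height functions $h_1,h_2$. Let $\mathcal G$ be the event that every line of $(M_1,M_2)$ that meets $D_n'$ is a loop of diameter at most $\ell$. If $\mathcal G$ fails, then $x\to y$ inside $D_n$ for some $x,y$ with $|x-y|\geq\ell/3$. By Proposition~\ref{prop:flat} and Lemma~\ref{lem:swap}(c), there is $c_1>0$ such that for large $n$,
\begin{equation} \label{eq:good}
\prob(\mathcal G^c)\leq e^{-c_1n}.
\end{equation}

On $\mathcal G$, call a point of $D_n'$ \emph{exposed} if it lies neither on nor inside any of these loops. The outermost loops bound disjoint compact sets of diameter at most $\ell$. Hence every segment of length $2\ell$ in $D_n'$ contains an exposed point. The function $h_1-h_2$ takes the same value at all exposed points, and we call this value $H$.

Suppose that $M_1$ is changed inside a strip of width $\ell$, and that $\mathcal G$ holds before and after the change. Take an exposed point at distance more than $2\ell$ from the strip and from $\partial D_n'$. The heights and the loops near this point are not affected, so $H$ does not change. The same applies to a change of $M_2$.

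Now assume, for a contradiction, that for arbitrarily large $n$ there is a chain as in the theorem with spectral gap at least $e^{-c_1n/2}$. We run it on pairs $(M_1,M_2)$, updating one randomly chosen coordinate at each step. This halves the gap. The indicator of $\mathcal G\cap\{H\geq1\}$ has Dirichlet form at most $\prob(\mathcal G^c)$. Its mean $q$ is at most $1/2$ by symmetry, so its variance is at least $q/2$. It follows that $q\leq4e^{-c_1n/2}$. By symmetry again, there is $c_2>0$ with
\begin{equation} \label{eq:rigid}
\prob(\mathcal G\cap\{H=0\})\geq1-e^{-c_2n}.
\end{equation}
We show that \eqref{eq:rigid} is incompatible with the variational principle.

\subsection{Log-concavity}

Let $S$ be the set of faces that meet a segment of length $2\ell$ through the centre of $D_n$. Then $|S|\leq Kn$. Let $m(f)$ be a median of $h(f)$ under $\pi_n$, and put
\[ p_k=\pi_n(h\geq m+k\text{ on }S),\qquad k\in\Z. \]

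Height functions form a distributive lattice. By \eqref{eq:height}, the pair $(h\wedge h',h\vee h')$ uses every edge as often as the pair $(h,h')$ does, so the two pairs have the same weight. In particular the FKG inequality holds for $\pi_n$. Adding a constant to a height function does not change its weight.

Take $h$ counted by $p_{k-1}$ and $h'$ counted by $p_{k+1}$. Then both $(h+1)\wedge h'$ and $((h+1)\vee h')-1$ have the boundary values $h_n^0$. The first is counted by $p_k$. So is the second, because it is at least $h'-1$. The four functions theorem \cite{AD} therefore gives
\begin{equation} \label{eq:logconcave}
p_{k-1}p_{k+1}\leq p_k^2.
\end{equation}
For a single face, this type of log-concavity is due to Sheffield \cite{Sh}.

\subsection{Conclusion of the proof}

Let $f\in S$. On $\mathcal G\cap\{H=0\}$, the number $|h_1(f)-h_2(f)|$ is at most the number of loops that surround $f$. If there are more than $R$ such loops, then one of them has diameter at least $c\sqrt R$. By Proposition~\ref{prop:flat}, Lemma~\ref{lem:swap}(c) and \eqref{eq:rigid}, the differences $h_1(f)-h_2(f)$ are therefore tight, uniformly in $f\in S$ and $n$. Hence for every $\theta'>0$ there is an integer $R$ with $\pi_n(|h(f)-m(f)|>R)\leq\theta'$ for all $f\in S$ and large $n$. We choose $\theta'$ so that $(1-\theta')^{|S|}\geq e^{-c_2n/3}$. The FKG inequality gives
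\[ p_{-R}\geq e^{-c_2n/3},\qquad \pi_n(h\leq m+R\text{ on }S)\geq e^{-c_2n/3}. \]

The segment that defines $S$ contains an exposed point on $\mathcal G$. So \eqref{eq:rigid} implies
\[ p_{R+1}\,\pi_n(h\leq m+R\text{ on }S)\leq\prob(h_1>h_2\text{ on }S)\leq e^{-c_2n}. \]
It follows that $p_{R+1}\leq e^{-c_2n/3}p_{-R}$. By \eqref{eq:logconcave}, we have $p_{k+1}\leq e^{-c_3n}p_k$ for all $k\geq R$, where $c_3=c_2/(6R+3)$. Thus for every $\delta>0$,
\begin{equation} \label{eq:upperp}
p_{\lfloor\delta n\rfloor}\leq e^{-c_3\delta n^2+O(n)}.
\end{equation}

On the other hand, let $\chi$ be smooth, compactly supported in $V$, and equal to $1$ on $U$. On the support of $\nabla\chi$, the values of $\nabla h_*$ lie in a compact set near which $\sigma$ is smooth. So $h_*+t\chi$ is admissible for small $|t|$, and $\mathcal F(h_*+t\chi)$ is a smooth function of $t$ with a minimum at $t=0$. Hence $\mathcal F(h_*+2\delta\chi)-\mathcal F(h_*)\leq K\delta^2$. By \eqref{eq:LLN} we have $m(f)=nh_*(f/n)+o(n)$, and then \eqref{eq:LDP} gives
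\[ p_{\lfloor\delta n\rfloor}\geq e^{-K\delta^2n^2-o(n^2)}. \]
For small $\delta$ this contradicts \eqref{eq:upperp}. Theorem~\ref{thm:slow} follows, with $c=c_1/2$. \qed

\section{Proof of Theorem \ref{thm:hexagon}(b)} \label{sec:hexb}

\subsection{The lower bound}

By Theorem~\ref{thm:slow} and \eqref{eq:relmix}, it suffices to prove the following lemma.

\begin{lemma} \label{lem:bubble}
For every gaseous slope $s_0$, the limit shape of the hexagon has a gas bubble with slope $s_0$.
\end{lemma}

We use two results of De Silva and Savin \cite[Theorem 1.3 and Section 4]{DS} on a minimizer $u$ of $\mathcal F$ in a planar domain.
\begin{enumerate}
\item[(R1)] The function $u$ is $C^1$ where it lies strictly between the smallest and the largest admissible functions.
\item[(R2)] The set where $\nabla u$ exists and lies in $\inter N$ is open, and $u$ is $C^1$ there. At every other interior point of the domain, $\operatorname{dist}(\nabla u,\partial N)$ tends to zero.
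\end{enumerate}

\begin{proof}
The graph of $h_*$ is a monotone surface $\Sigma$ in a box $[0,a_1]\times[0,a_2]\times[0,a_3]$, viewed from the direction $(1,1,1)$. Its normals have non-negative coordinates, and slopes in $\inter N$ correspond to normals with positive coordinates. Let $\mathcal L\subset\Omega$ be the open set in (R2).

\medskip
\emph{Step 1: the map $\nabla h_*:\mathcal L\to\inter N$ is proper.} By (R2) we only need to consider a point $P\in\partial\Omega$. The one or two sides through $P$ are edges of the box that lie in a common face. In a small disc around $P$, extend $h_*$ outside $\Omega$ by the affine function that describes the plane of this face.

The sides through $P$ extend to diameters of the disc. Along these diameters the extended function has the extremal derivative allowed by $N$, so every competitor agrees with it there. The diameters cut the disc into sectors. The function is $h_*$ on one sector and affine on the others, so it is a minimizer on each of them. It is thus a minimizer in the disc, and (R2) shows that $\operatorname{dist}(\nabla h_*,\partial N)\to0$ at $P$.

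\medskip
\emph{Step 2: if $\mathcal L$ is empty, then $h_*(x)-s\cdot x$ has no local extremum in $\Omega$ for any $s\in\inter N$.} Suppose there is a local minimum at $x_0$; maxima are treated in the same way. For $0<\varepsilon\ll\delta\ll1$ put
\[ w(x)=h_*(x_0)+s\cdot(x-x_0)+\varepsilon-\delta|x-x_0|. \]
The component $\Delta$ of $\{w>h_*\}$ that contains $x_0$ lies in a small disc around $x_0$. The functions $\nabla h_*$ and $\nabla w$ have the same average over $\Delta$, and it is within $\delta$ of $s$. By strict convexity, $\sigma$ exceeds a supporting plane at $s$ by at least some $c>0$ on $\partial N$. As $\nabla h_*\in\partial N$ a.e., the average of $\sigma(\nabla h_*)$ over $\Delta$ is at least $\sigma(s)+c-O(\delta)$. The average of $\sigma(\nabla w)$ is $\sigma(s)+O(\delta)$. So replacing $h_*$ by $w$ on $\Delta$ lowers $\mathcal F$, which is impossible.

\medskip
\emph{Step 3: $\mathcal L$ is not empty.} Suppose it is. By (R1), the part $\Sigma^\circ$ of $\Sigma$ in the open box is $C^1$, and each of its normals has a zero coordinate. By Step 2, it is enough to find a linear form with positive coefficients that has a local extremum on $\Sigma$ at a point above $\Omega$.

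Suppose first that $\Sigma^\circ$ is empty or that all its normals are coordinate vectors. Then each component of $\Sigma^\circ$ is a full cross-section of the box. So after permuting coordinates, the solid below $\Sigma$ is a slab $\{Z\leq t\}$ with $0\leq t\leq a_3$. The form $X+Y+Z$ has a minimum at $(0,0,t)$ if $t<a_3$, and a maximum at $(a_1,a_2,a_3)$ if $t=a_3$.

Otherwise we may assume that some normal has positive $X$- and $Y$-coordinates. All nearby normals then have $Z$-coordinate zero, so $\Sigma^\circ$ is locally a vertical cylinder over a $C^1$ arc $\gamma$. Along each vertical line the normal is constant. By continuity the line stays in $\Sigma^\circ$ up to the top and bottom of the box, so $\Sigma\supset\gamma\times[0,a_3]$. Take an interior point $(X_0,Y_0)$ of $\gamma$ at maximal distance from its chord. There a form $\kappa_1X+\kappa_2Y$ with $\kappa_1,\kappa_2>0$ has an extremum on $\gamma$. If this is a minimum, then $\kappa_1X+\kappa_2Y+Z$ has a local minimum on $\Sigma$ at $(X_0,Y_0,0)$. If it is a maximum, then this form has a local maximum at $(X_0,Y_0,a_3)$.

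\medskip
\emph{Step 4.} By Steps 1 and 3 and Lemma~\ref{lem:degree}, $\nabla h_*$ maps a component of $\mathcal L$ properly onto $\inter N$. Consider the preimage of a small open disc around $s_0$, and let $U$ be a component of it on which $s_0$ is attained. Then $\overline U\subset\mathcal L$, and $U$ satisfies Definition~\ref{def:bubble}.
\end{proof}

\subsection{The upper bound}

This part holds for all periodic weights. The Glauber dynamics is monotone and has non-negative spectrum, so its second eigenvalue has an eigenfunction $\phi$ that is increasing in $I$ \cite[Chapter 22]{LPW}. We have to show that $\Var\phi\leq e^{Kn}\mathcal E(\phi)$, where $\mathcal E$ is the Dirichlet form. A \emph{diagonal} will be a line of cubes in the direction $(1,1,1)$. Let $I^-$ be obtained from $I$ by removing the top cube from each diagonal that meets $I$.

Take two independent tilings and exchange them along their loops, one loop at a time, in an order that depends only on the undirected loops. This turns the first tiling into the second in at most $Kn^2$ steps, and every intermediate tiling has law $\pi$. Of two consecutive piles, the smaller one lies between $I^-$ and $I$, where $I$ is the larger one. As $\phi$ is increasing, the Cauchy--Schwarz inequality gives
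\begin{equation} \label{eq:layer}
\Var\phi\leq Kn^4\,\E\bigl(\phi(I)-\phi(I^-)\bigr)^2.
\end{equation}

Order the cubes lexicographically by $(Z,Y,X)$, and denote this order by $\prec$. For a cube $q_0=(X_0,Y_0,Z_0)$, let $I^{q_0}=I^-\cup\{q\in I:q\prec q_0\}$. These piles, followed by $I$, form a path of single flips from $I^-$ to $I$. The pile $I^{q_0}$ is obtained from $I$ by lowering the height by one on the set $S$ of diagonals that contain a cube $q\succeq q_0$ of $I$.

The first cube $q\succeq q_0$ on a diagonal lies in one of the four planes $X=1$, $Y=1$, $Z=Z_0$, $Z=Z_0+1$. In each of these planes, the cubes $q\succeq q_0$ of $I$ form a skew Young diagram. So $S$ is the union of the projections of four skew Young diagrams. It has perimeter $O(n)$, and there are at most $e^{Kn}$ possibilities for it.

The tilings $I$ and $I^{q_0}$ differ only along the boundary of $S$, so $\pi(I)\leq e^{Kn}\pi(I^{q_0})$. Also, $I$ is determined by $I^{q_0}$ and $S$. Hence the law of $I^{q_0}$ is at most $e^{Kn}\pi$. Applying the Cauchy--Schwarz inequality along the path, we see that the right-hand side of \eqref{eq:layer} is at most $e^{Kn}\mathcal E(\phi)$. In view of \eqref{eq:relmix}, this completes the proof of Theorem~\ref{thm:hexagon}(b). \qed

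\section{Proofs of Theorem \ref{thm:hexagon}(a) and Corollary \ref{cor:alpha}} \label{sec:hexa}

\subsection{A conservation law}

Let $g=0$. By a theorem of Kenyon and Okounkov \cite[Theorem 3 and Section 5]{KO}, the weights are isoradial up to a gauge transformation and a magnetic field, neither of which changes $\pi$. After a M\"obius map from the circle to the real line, this means the following. There are $p$-periodic real sequences with $\xi_i<\zeta_m<\eta_j$ for all $i,j,m$, such that the horizontal step from $(m,y)$, the diagonal step from $(m,y)$, and the hole at $(m,y)$ have the weights
\begin{equation} \label{eq:isoradial}
\zeta_m-\xi_y,\qquad\eta_{m-y}-\zeta_m,\qquad\eta_{m-y}-\xi_y,
\end{equation}
respectively. Up to a constant factor, we may ignore the holes and give the weight $(\eta_{m-y}-\xi_y)^{-1}$ to each point visited by a path.

Define $f_m^\pm:\Z\to\R$, up to a common constant, by
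\[ f_m^-(y)-f_m^+(y)=\frac1{\zeta_m-\xi_y},\qquad f_m^-(y)-f_m^+(y+1)=-\frac1{\eta_{m-y}-\zeta_m}. \]
The increments of both functions lie between $c$ and $K$. Let $F_m^-$ be the sum of $f_m^-$ over the positions of the paths in column $m$, and let $F_m^+$ be the sum of $f_m^+$ over their positions in column $m+1$. Then
\[ J_m=F_m^--F_m^+ \]
is the logarithmic derivative of the weight of the tiling with respect to $\zeta_m$, where $\zeta_0,\ldots,\zeta_{L-1}$ are regarded as independent variables.

\begin{lemma} \label{lem:conservation}
\begin{enumerate}
\item[\rm (a)] If $0\leq k\leq L-1-p$, then $\E[J_k-J_{k+p}\mid\text{columns $k$ and $k+p+1$}]=0$.
\item[\rm (b)] If $0\leq k\leq L-1$, then $\E[J_k\mid\text{column }k]$ is an increasing function of column $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_m$, $\zeta'=\zeta_{m+1}$ and $j=m-y$. The weight for one path to go from $(m,y)$ to $(m+2,y+1)$ is
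\[ \frac{(\zeta-\xi_y)(\eta_{j+1}-\zeta')}{\eta_{j+1}-\xi_y}+\frac{(\eta_j-\zeta)(\zeta'-\xi_{y+1})}{\eta_j-\xi_{y+1}}. \]
When $\zeta$ and $\zeta'$ are interchanged, the first term changes by $\zeta'-\zeta$ and the second by $\zeta-\zeta'$. So the sum is symmetric. The weights to go to $(m+2,y)$ and $(m+2,y+2)$ are clearly symmetric too. By the Lindstr\"om--Gessel--Viennot lemma, the partition function between two fixed columns is a symmetric function of the variables $\zeta_m$ between them. This is a form of the well-known star-triangle invariance of isoradial weights.

Since $\zeta_k=\zeta_{k+p}$, the derivatives of the partition function with respect to these two variables are equal, which is (a). For (b), we use the symmetry to move $\zeta_k$ to the last position, next to the fixed column $L$. In the reordered model, the logarithmic derivative with respect to this variable is the expectation of an increasing function of column $L-1$. This expectation is increasing in column $k$ by the FKG inequality.
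\end{proof}

\subsection{Proof of Theorem \ref{thm:hexagon}(a)}

Let $k^*$ be the largest multiple of $p$ below $L$. For $k=0,p,\ldots,k^*$, let \emph{block} $k$ consist of the columns $k+1,\ldots,\min(k+p,L-1)$. The last block may be empty. A step of the \emph{block dynamics} chooses a block uniformly at random and resamples it from its conditional law.

By Lemma~\ref{lem:blocks} below, $\Var\phi\leq n^K\sum_k\E\Var_k\phi$ for every function $\phi$, where $\Var_k$ is the conditional variance in block $k$. By Lemma~\ref{lem:oneblock}, each term of the sum is at most $n^K\mathcal E(\phi)$. Hence $\Trel\leq n^K$, and the theorem follows from \eqref{eq:relmix}. It remains to prove the two lemmas.

\subsection{The block dynamics}

As in \cite{LRS}, we look for a supermartingale. Lemma~\ref{lem:conservation} provides one, although it only sees two columns in each period.

\begin{lemma} \label{lem:blocks}
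The block dynamics has mixing time, and hence relaxation time, at most $n^K$.
\end{lemma}

\begin{proof}
We couple two copies $I\subset\widetilde I$ of the dynamics. In each step we first resample the same block in both copies, using a coupling that preserves the inclusion. Then, with probability $n^{-5}$, we make $2p$ \emph{extra updates}. Each of them picks a uniformly random cube of that block and resamples its presence, given all other cubes, with the same random number in both copies. The extra updates preserve the inclusion. They also preserve the conditional law of the block, so each copy is still the block dynamics.

Write $\Delta F=F(\widetilde I)-F(I)$, and put
\[ \Phi=\sum_{k=0,p,\ldots,k^*}(\Delta F_k^-+\Delta F_k^+). \]
Call the columns $k$ and $k+1$, for $k=0,p,\ldots,k^*$, and the cubes in them, \emph{observed}. Each observed cube of $\widetilde I\setminus I$ contributes between $c$ and $K$ to $\Phi$, and other cubes contribute nothing. So $0\leq\Phi\leq Kn^3$.

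For $k<k^*$, an update of block $k$ only affects the terms $\Delta F_k^++\Delta F_{k+p}^-$. By Lemma~\ref{lem:conservation}(a), their new expectation is $\Delta F_k^-+\Delta F_{k+p}^+$. So the expected change of $\Phi$ is $\Delta J_k-\Delta J_{k+p}$. An update of the last block only affects $\Delta F_{k^*}^+$. By Lemma~\ref{lem:conservation}(b), its new expectation is at most $\Delta F_{k^*}^-$, so the expected change is at most $\Delta J_{k^*}$. The sum over all blocks is at most $\Delta J_0=-\Delta F_0^+\leq0$. Thus the values $\Phi_t$ of $\Phi$ at time $t$ form a supermartingale. Expanding $(Kn^3-\Phi_{t+1})^2$, we obtain
\begin{equation} \label{eq:QV}
\sum_{t\geq0}\E(\Phi_{t+1}-\Phi_t)^2\leq Kn^6.
\end{equation}

Next we show that $\Phi$ fluctuates as long as it is positive. The \emph{level} of a cube is $X+Y+Z$. Call a step \emph{favourable} if, just before the extra updates, the updated block contains a cube $q$ that has minimal level among all observed cubes of $\widetilde I\setminus I$. In that case let $Q$ be the set of cubes below $q$, including $q$, that are missing from $I$. Then $Q\subset\widetilde I$, and $q$ is the only observed cube in $Q$.

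If $q'\in Q$, then all cubes between $q'$ and $q$ are in $Q$. The cubes $q-(0,0,1)$ and $q-(1,1,0)$ are in the column of $q$, so they are not in $Q$. Hence $Q$ consists of two runs of cubes that start at $q$, in the directions $(-1,0,0)$ and $(0,-1,0)$. These runs stop before the next observed or fixed column. So $Q$ lies in the updated block, and $|Q|\leq2p$.

With probability at least $n^{-K}$, the extra updates add $Q$ to $I$ and change nothing else, which lowers $\Phi$ by at least $c$. With probability at least $1/2$ there are no extra updates. For one of these two outcomes, $|\Phi_{t+1}-\Phi_t|\geq c/2$. Therefore
\begin{equation} \label{eq:favourable}
\E(\Phi_{t+1}-\Phi_t)^2\geq n^{-K}\,\prob(\text{the step is favourable}).
\end{equation}

Consider a step that is not favourable and has no extra updates, after which $\Phi>0$. The minimal level of the observed cubes of $\widetilde I\setminus I$ has not decreased, and it is not attained in the updated block. So a sequence of such steps that visits every block increases the minimal level strictly. The levels are at most $3n$.

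With probability at least $1/2$, a window of $n^4$ steps has no extra updates and contains $3n$ consecutive sequences that each visit every block. If $\Phi>0$ at the start of such a window, then the window contains a favourable step, or else $\Phi$ jumps to $0$ from a value of at least $c$. By \eqref{eq:favourable}, each window therefore contributes at least $n^{-K}\prob(\Phi>0\text{ at its start})$ to \eqref{eq:QV}.

The value $\Phi=0$ is absorbing. It follows that $\prob(\Phi_t>0)\leq1/8$ at some time $t\leq n^K$. Once $\Phi=0$, the two copies agree on the columns next to each block, and they coalesce as soon as every block has been updated again. Taking $I$ arbitrary and $\widetilde I$ equal to the full box, we obtain the lemma.
\end{proof}

\subsection{Flips inside one block}

\begin{lemma} \label{lem:oneblock}
Let $\pi'$ be the conditional law of one block, given the rest of the tiling. Then for every function $\phi$,
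\[ \Var_{\pi'}\phi\leq n^K\sum\pi'(I)\bigl(\phi(I)-\phi(I')\bigr)^2, \]
where the sum is over all pairs $I,I'$ that differ by a flip in the block.
\end{lemma}

\begin{proof}
We describe a pile by the heights $\lambda(X,Y)\in\{0,\ldots,A\}$ of its stacks. These are fixed except for at most $p$ consecutive values of $X-Y$. The weight is a product over the stacks. By periodicity, the logarithm of the factor of a stack is a linear function of its height plus $O(1)$.

Let $\lambda,\lambda'$ be independent with law $\pi'$. For $t=0,\ldots,A$ put
\[ \lambda^t=\min(\lambda,t)+\max(\lambda',t)-t,\qquad\bar\lambda^t=\min(\lambda',t)+\max(\lambda,t)-t. \]
Both expressions are increasing in $\lambda$ and $\lambda'$, so they define piles, and these piles have the prescribed fixed stacks. We have $\lambda^0=\lambda'$, $\lambda^A=\lambda$ and $\lambda^t+\bar\lambda^t=\lambda+\lambda'$.

Call a site \emph{exceptional} if exactly one of $\lambda,\lambda'$ exceeds $t$ there. The Young diagrams $\{\lambda>t\}$ and $\{\lambda'>t\}$ agree except for $p$ consecutive values of $X-Y$. So there are at most $p^2$ exceptional sites. At any other site, $(\lambda^t,\bar\lambda^t)$ equals $(\lambda,\lambda')$ if both values are at most $t$, and it equals $(\lambda',\lambda)$ if both exceed $t$. Hence
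\[ \pi'(\lambda)\pi'(\lambda')\leq K\pi'(\lambda^t)\pi'(\bar\lambda^t). \]
Moreover, $(\lambda,\lambda')$ is determined by $(\lambda^t,\bar\lambda^t)$ together with the list of exceptional sites and the values there. It follows that the law of $\lambda^t$ is at most $n^K\pi'$.

Finally, $\lambda^{t+1}-\lambda^t=1_{\lambda>t}-1_{\lambda'>t}$. So $\lambda^t$ is joined to $\lambda^{t+1}$ by at most $p^2$ flips in the block, passing through their minimum, and each flip changes the weight by a bounded factor. The lemma follows by applying the Cauchy--Schwarz inequality to $\phi(\lambda)-\phi(\lambda')$ along the resulting path of at most $p^2A$ flips.
\end{proof}

\subsection{Proof of Corollary \ref{cor:alpha}}

If $\alpha_{j+2}=\alpha_j$ for all $j$, then $g=0$, as shown in \cite[Section 1.3]{GK}. By Theorem~\ref{thm:hexagon}, it remains to prove the converse. Let $t(m,y)$ be the weight of the horizontal step from $(m,y)$, so that $t(m,y)=\alpha_{m+1}$ for even $y$ and $t(m,y)=1$ for odd $y$.

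If $g=0$, then the flip that moves a path from $(m,y)$ to $(m,y+1)$ changes these weights and the weights \eqref{eq:isoradial} by the same factor. With $j=m-1-y$, this means that
\begin{equation} \label{eq:faceweights}
\frac{t(m,y+1)}{t(m-1,y)}=\frac{\zeta_m-\xi_{y+1}}{\zeta_{m-1}-\xi_y}\cdot\frac{\eta_j-\zeta_{m-1}}{\eta_{j+1}-\zeta_m}\cdot\frac{\eta_{j+1}-\xi_y}{\eta_j-\xi_{y+1}}.
\end{equation}
We multiply over one period with $j$ fixed. This shows that $\prod_{i=1}^p\frac{\eta-\zeta_i}{\eta-\xi_i}$ has the same value at $\eta=\eta_j$ and at $\eta=\eta_{j+1}$. The product is strictly increasing for $\eta>\max_i\zeta_i$, so $\eta_j=\eta$ is constant.

Put $\hat\zeta_m=(\eta-\zeta_m)^{-1}$ and $\hat\xi_y=(\eta-\xi_y)^{-1}$. Then \eqref{eq:faceweights} says that
\[ \hat\zeta_m-\hat\xi_y=u_{m-y}\,t(m,y) \]
for a positive periodic sequence $u$. Taking $y=1$ and $y=3$, we find that $u_{m-1}-u_{m-3}=\hat\xi_3-\hat\xi_1$ does not depend on $m$. As $u$ is periodic, this difference is zero. So $u_m$ and $\hat\zeta_m=\hat\xi_1+u_{m-1}$ are $2$-periodic in $m$, and therefore so is $\alpha_{m+1}=(\hat\zeta_m-\hat\xi_0)/u_m$. \qed

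\end{document}
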